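# PHASE TRANSITIONS AND EQUILIBRIA FOR INTERACTING SYSTEMS WITH LINEAR NOISE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a class of mean-preserving linear systems on $[0,\infty)^{\mathbb Z^d}$ that contains the parabolic Anderson model with Brownian noise, the generalized potlatch and smoothing processes, and the binary contact path process. We show that:

(A) Each system either dies out exponentially fast or has equilibria with finite moments of all orders below $1+2/d$. The former always occurs for $d\le2$.

(B) For $d\ge3$, the system survives on the boundary between these two cases, where its moment exponent equals $1+2/d$. Equilibria with finite variance are always separated from extinction by a regime of equilibria with infinite variance.

(C) For the classical examples, no shift-invariant equilibrium has infinite mean, even when the system dies out. This answers, for shift-invariant measures, a question of Durrett and Liggett (1983). The answer is opposite to the one they found in mean field.

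(D) For interacting diffusions with a nonlinear diffusion function $g(x)\sim bx^2$, the threshold between survival and extinction does not depend on $g$.

## 1. Introduction and main results

### 1.1. Motivation and background

Greven and den Hollander [11] described three regimes for interacting diffusions with diffusion function $bx^2$: equilibria with finite variance for $b<b_2$, equilibria with infinite variance for $b_2\le b<b_*$, and extinction for $b>b_*$. They conjectured that $b_*>b_2$, and asked what happens at $b_*$ and whether extinction above $b_*$ is exponentially fast. We address three broader questions behind their work.

(1) *Is this picture general?* It is predicted in [11], Section 1.1, for the potlatch and smoothing processes of Holley and Liggett [13] and for related systems. The classical theory ([19], Chapter IX) gives a second moment condition for survival and separate conditions for extinction, with a gap between them.

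(2) *Are there other equilibria?* Durrett and Liggett [10] asked whether a system that has no nontrivial equilibrium with finite mean can have one with infinite mean. They showed that the mean-field versions of the processes in [13] do. The question is not settled by [11], where only equilibria with finite mean are excluded in the extinction regime.

(3) *Is the threshold universal?* In [11], Section 1.4, all diffusion functions with $g(x)\sim bx^2$ are placed in one class, but only $g(x)=bx^2$ is treated. For other $g$, survival was known under a second moment condition [8, 21].

The closest earlier work is on directed polymers in discrete time with i.i.d. positive site weights. For these, Junk and Lacoin [15, 16, 17], building on Junk [14], proved that extinction is exponentially fast and that the critical system survives with exponent $1+2/d$. Their result at criticality uses that the second moment threshold is not sharp, which comes from the theory of random walk pinning [1, 5, 6]. For the parabolic Anderson model, [4, 5, 6] contain results on $b_*>b_2$, and exponential extinction for $d\le2$ is due to Bertin [2]. Localization for linear systems was studied by Nagahata and Yoshida [20].

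Our Theorems 1.1–1.2 establish the picture of Junk and Lacoin for systems whose weights may vanish, may be correlated in space, and need not depend monotonically on a parameter. The proofs do not use pinning results. To our knowledge, Theorem 1.4(b) and Theorem 1.5 are new even for interacting diffusions.

### 1.2. Open problems

We do not address the following.

(A) Remove the spreading condition (S) from Theorem 1.4(b), and classify the equilibria that are not shift-invariant.

(B) Allow unbounded jumps.

(C) In Theorem 1.5, prove uniqueness of the equilibrium and treat $b=b_*$.

### 1.3. Outline

Sections 1.4–1.6 contain the model and the results. Section 2 gives moment estimates. Section 3 contains the two main tools: a bound obtained by counting the opportunities to form a high peak, and a finite-time criterion for survival. Section 4 proves the theorems.

### 1.4. The model

Let $|x|$ be the supremum norm on $\mathbb Z^d$, put $B_R=\{x:|x|\le R\}$, and fix $r\in\mathbb N$. The *data* of a system are:

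(i) migration rates $a:B_r\setminus\{0\}\to[0,\infty)$;

(ii) a diffusion parameter $b\ge0$;

(iii) a finite measure $\Pi$ on the vectors $w\in[0,r]^{B_r}$.

At rate $\Pi(dw)$, the mass $X_z$ is removed from site $z$ and each site $z+x$ receives $w_xX_z$. Put $\bar w=w-\delta_0$ and $q(x)=a(x)+\int w_x\Pi(dw)$. Normalized to preserve the mean, the system is

$$dX_y=\sum_xq(x)[X_{y-x}-X_y]\,dt+\sqrt b\,X_y\,dW_y+\sum_z\int X_z(t-)\,\bar w_{y-z}\,\widetilde N_z(dt,dw).\tag{1.1}$$

Here the $W_y$ are independent Brownian motions, and the $\widetilde N_z$ are independent compensated Poisson measures with intensity $dt\,\Pi(dw)$. Throughout we assume that

$$\{x:q(x)>0\}\text{ generates }\mathbb Z^d,\qquad \sigma^2:=b+\int(\|w\|_1-1)^2\,\Pi(dw)>0.\tag{1.2}$$

The solution is $X(t)=X(s)Z_{s,t}$, where $Z_{s,t}(x,y)\ge0$ is the total weight of the paths from $(s,x)$ to $(t,y)$ in the Feynman–Kac representation. A path jumps by $x'$ with weight $a(x')\,du$. When it meets a Poisson mark $w$, it moves by $x'$ with weight $w_{x'}$. It also collects the factor $e^{\sqrt b\int dW}$ and a deterministic normalization. Thus *the weight of a path depends only on the noise at the space-time points that it visits.* The mean $EZ_{0,t}=P_t$ is the kernel of the random walk with jump rates $q$.

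The *dual system* has kernel $Z^*_{s,t}(x,y)=Z_{-t,-s}(y,x)$, taken right-continuous in $t$. Its jumps replace $X_z$ by $\sum_xw_xX_{z+x}$. We write $Z_t=Z_{0,t}(0,\cdot)$ and $Z^*_t=Z^*_{0,t}(0,\cdot)$. The total masses $\|Z_t\|_1$ and $\|Z_t^*\|_1$ are martingales. Started from the constant $\Theta$, the system (1.1) has $X_0(t)\overset{d}{=}\Theta\|Z^*_t\|_1$.

The main examples are:

- *Parabolic Anderson model:* $\Pi=0$.
- *Generalized potlatch:* $a=0$, $b=0$, and $w=U\mathsf p$ at rate 1. Here $\mathsf p$ is a probability vector and $U\ge0$ is bounded and nonconstant with mean 1. The dual is the *generalized smoothing process*.
- *Binary contact path process* [12]: $a=0$, $b=0$, $w=0$ at rate 1, and $w=\delta_0+\delta_e$ at rate $\lambda$ for each unit vector $e$. Up to normalization, $Z_t$ counts the infection paths of the contact process.

Our basic quantities are

$$K_p(t)=\sum_yE[Z_t(y)^p],\qquad p^*=\sup\{p\ge1:K_p(t)\le1\text{ for all }t\},\tag{1.3}$$

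which are the same for the dual, and

$$L=\int_{[-\pi,\pi]^d}\frac{b+\int|\widehat w(k)-1|^2\,\Pi(dw)}{2\sum_xq(x)(1-\cos k\cdot x)}\,\frac{dk}{(2\pi)^d}.\tag{1.4}$$

By (1.2), $L=\infty$ if and only if $d\le2$. For the parabolic Anderson model, $L=b/b_2$.

### 1.5. Phase transitions

**Theorem 1.1.** *Every system lies in exactly one of the following regimes. The conclusions also hold with $Z^*$ in place of $Z$.*

(I) *$L<1$. Then $p^*\ge2$ and $\|Z_t\|_1$ is bounded in $L^2$.*

(II) *$L\ge1$ and $p^*>1$. Then $d\ge3$ and $1+2/d\le p^*\le2$, with $p^*=2$ if and only if $L=1$. The martingale $\|Z_t\|_1$ is bounded in $L^p$ for $p<p^*$. It is unbounded in $L^2$, and in $L^p$ for $p>p^*$.*

(III) *$p^*=1$. Then there are $\theta\in(0,1)$ and $c,C>0$ such that $E\|Z_t\|_1^\theta\le K_\theta(t)\le Ce^{-ct}$.*

*Regime* (III) *occurs if and only if $\sum_yE[Z_t(y)\log Z_t(y)]>0$ for some $t$.*

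In particular, a system survives if and only if its dual does. We topologize the data by convergence of $a,b$ and weak convergence of $\Pi$.

**Theorem 1.2.** *Let $d\ge3$. Regime* (III) *is open, and $p^*\wedge2$ is continuous on its complement. On the boundary of regime* (III) *we have $p^*=1+2/d$.*

Hence every continuous path of data from (I) to (III) spends a nondegenerate interval in (II), and it meets every exponent in $[1+2/d,2]$.

**Corollary 1.3.** *Let $d\ge3$.*

(a) *For the parabolic Anderson model, $b_*>b_2$, the system survives at $b_*$, and it dies out exponentially fast for every $b>b_*$.*

(b) *For the binary contact path process there is a smallest $\lambda_*$ with $p^*>1$, and $\lambda_c<\lambda_*<\lambda_2$. Here $\lambda_c$ is the critical value of the contact process, and $\lambda_2$ is Griffeath's bound, at which $L=1$.*

Part (a) is the continuous-time counterpart of [15, 17]. For finite range kernels it solves problem (C) of [11] and disproves the extinction at $b_*$ conjectured there. An analogue of $\lambda_c<\lambda_*$ was proved by Lacoin [18] for spread-out oriented percolation in high dimension.

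### 1.6. Equilibria and universality

An *equilibrium* is a probability measure on $[0,\infty)^{\mathbb Z^d}$ that is preserved by the evolution. No moment or growth condition is imposed. In regime (III) we use the following spreading condition.

**(S)** There are $C_0\ge1$ and $c_0>0$ such that $\sum_{|y|\le C_0t}P(Z_t(y)\ge e^{-C_0t})\ge c_0t^d$ for all large $t$.

**Theorem 1.4.** *The following holds for the system and for its dual.*

(a) *In regimes* (I) *and* (II) *there is, for each $\Theta\in[0,\infty)$, a shift-ergodic equilibrium $\nu_\Theta$ with mean $\Theta$. It attracts every shift-ergodic initial law with mean $\Theta$. Every shift-invariant equilibrium is a mixture of the $\nu_\Theta$.*

(b) *In regime* (III), *if* (S) *holds, then $\delta_{\underline0}$ is the only shift-invariant equilibrium.*

*The conclusion of* (b) *holds throughout regime* (III) *for the parabolic Anderson model, for the binary contact path process, and for potlatch and smoothing with $\mathsf p$ symmetric and $E\log U>-\infty$.*

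Finally, consider the nonlinear system

$$dX_y=\sum_xa(x)[X_{y-x}-X_y]\,dt+\sqrt{g(X_y)}\,dW_y,\qquad X(0)\equiv\Theta\in(0,\infty).\tag{1.5}$$

Here $g$ is locally Lipschitz, $g(0)=0$, $g>0$ on $(0,\infty)$, and $g(x)/x^2\to b\in(0,\infty)$ as $x\to\infty$. This system is well posed [22]. Let $b_*$ and $p^*(b)$ refer to the parabolic Anderson model with the same $a$, with $b_*=0$ for $d\le2$.

**Theorem 1.5.** (a) *If $b<b_*$, then $\sup_tE[X_0(t)^p]<\infty$ for all $1\le p<p^*(b)\wedge2$, and* (1.5) *has a shift-invariant equilibrium with mean $\Theta$.*

(b) *If $b>b_*$, then $X_0(t)\to0$ in probability.*

## 2. Moment calculations

Constants $c,C$ may change from line to line. For a function of time, a hat denotes the Laplace transform.

### 2.1. Basic properties

Put $k_p(t)=\sum_yP_t(0,y)^p$. By the local limit theorem,

$$k_p(t)\asymp(1+t)^{-d(p-1)/2},\qquad p\ge1.\tag{2.1}$$

The jumps are bounded, so Itô's formula and Gronwall's lemma give $E\|Z_t\|_1^p\le e^{C_pt}$, and likewise for $Z^*$. Hölder's inequality gives

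$$E[Z_t(y)^p]\le P_t(0,y)^s\,E[Z_t(y)^{p'}]^{1-s},\qquad 1\le p<p',\quad s=\frac{p'-p}{p'-1}.\tag{2.2}$$

The function $p\mapsto K_p(t)$ is log-convex and $K_1\equiv1$. Therefore the set in (1.3) is a closed interval. Since $Z_{t+s}=Z_tZ_{t,t+s}$ with independent factors,

$$K_p(t+s)\ge K_p(t)K_p(s)\quad(p\ge1),\qquad K_p(t+s)\le K_p(t)K_p(s)\quad(p\le1).\tag{2.3}$$

Jensen's inequality gives $K_p\ge k_p$ for $p\ge1$ and $K_p\le k_p$ for $p\le1$. Hence $K_p$ grows exponentially if $p>p^*$. If $\theta<1$ and $K_\theta(t)<1$ for one $t$, then $K_\theta$ decays exponentially; this is the criterion of Comets and Vargas [7].

Let $Z^R$ be the kernel restricted to paths that stay within distance $R$ of their starting point. Then $Z^R\uparrow Z$, and $E\|Z_t-Z^R_t\|_1$ is the probability that the random walk leaves $B_R$ by time $t$. The law of $Z^R_t$ depends continuously on the data, because $Z_t^R$ solves a finite-dimensional linear equation. Together with the moment bounds above, this shows that $K_p(t)$ and $E\|Z_t\|_1^p$ are continuous in the data.

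### 2.2. Moments of order at most two

**Lemma 2.1.** *Let $1<p\le2$ and let $f\ge0$ be summable. Then*

$$E\|fZ_{0,t}P_u\|_p^p\le\|fP_{t+u}\|_p^p+C\int_0^tE\|fZ_{0,s}\|_p^p\,k_p(t+u-s)\,ds,\tag{2.4}$$

$$E\|fZ_{0,t}\|_p^p\le\|fP_t\|_p^p+C\int_0^t\|fP_s\|_p^p\,K_p(t-s)\,ds,\tag{2.5}$$

$$E\|Z_t\|_1^p\vee E\|Z^*_t\|_1^p\le1+C\int_0^tK_p(s)\,ds.\tag{2.6}$$

*The constant $C$ is locally uniform in the data.*

*Proof.* For bounded $h\ge0$, consider the nonnegative martingale $m_s=fZ_{0,s}P_{t-s}h$, and apply Itô's formula to $m_s^p$. For the jumps use

$$|m+\Delta|^p\le m^p+pm^{p-1}\Delta+2|\Delta|^p.$$

For the Brownian part, write $m_s=\sum_zm_s(z)$ with $m_s(z)=(fZ_{0,s})(z)(P_{t-s}h)(z)$, and use $m_s^{p-2}m_s(z)^2\le m_s(z)^p$. This gives

$$E(fZ_{0,t}h)^p\le(fP_th)^p+C\int_0^t\sum_zE[(fZ_{0,s})(z)^p]\sum_{x\in B_r}(P_{t-s}h)(z+x)^p\,ds.$$

Take $h=P_u(\cdot,y)$ and sum over $y$ to get (2.4). The same argument for the backward martingale $fP_sZ_{s,t}h$ gives

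$$E(fZ_{0,t}h)^p\le(fP_th)^p+C\int_0^t\sum_z(fP_s)(z)^p\sum_{x\in B_r}E[(Z_{s,t}h)(z+x)^p]\,ds.$$

Take $h=\delta_y$ and sum over $y$ to get (2.5). For (2.6), take $(f,h)=(\delta_0,1)$ in the first inequality and $(f,h)=(1,\delta_0)$ in the second. $\square$

For $p=2$ the forward computation is exact. Put $\ell(t)=b\,k_2(t)+\int\|\bar wP_t\|_2^2\,\Pi(dw)$ and $v(t)=E\|Z_t^*\|_1^2$. Then

$$K_2=k_2+K_2*\ell,\qquad E\|Z_t\|_1^2=1+\sigma^2\int_0^tK_2,\qquad v=1+v*\ell.\tag{2.7}$$

By Parseval's identity, $\int_0^\infty\ell=L$ and $\ell(t)\sim\sigma^2k_2(t)$. The renewal equations (2.7) yield the following classical trichotomy.

**Lemma 2.2.** (a) *If $L<1$, then $\int_0^\infty K_2<\infty$ and $p^*\ge2$.*

(b) *If $L=1$, then $p^*\ge2$ and $\widehat K_2(\lambda)\ge c\lambda^{-1/2}$ for $\lambda\le1$.*

(c) *If $L>1$, then $p^*<2$.*

*Moreover, both total masses are unbounded in $L^2$ when $L\ge1$.*

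*Proof.* We have $\widehat K_2=\widehat k_2/(1-\widehat\ell)$ when $\widehat\ell<1$. Hence $K_2$ grows exponentially exactly when $L>1$. If $L=1$, then $d\ge3$, so $1-\widehat\ell(\lambda)=\int(1-e^{-\lambda t})\ell(t)\,dt\le C\lambda^{1/2}$. The last claim follows from the last two identities in (2.7). $\square$

### 2.3. The third moment when $L=1$

The next lemma is a form of the marginal relevance phenomenon behind [1, 6].

**Lemma 2.3.** *If $L=1$, then $p^*<3$.*

*Proof.* Put $\Gamma_t(x)=\sum_yE[Z_{0,t}(x,y)Z_{0,t}(0,y)]$. For $e\ne0$ define a seminorm and a constant by

$$[\psi]_e^2=b\,\psi(e)^2+\int\Big(\sum_x\bar w_x\psi(e+x)\Big)^2\Pi(dw),\qquad c_e=\sum_yE[Z_1(y)Z_1(y+e)^2].$$

*Step 1. There is an $e\ne0$ with $c_e>0$ and $\int_0^\infty[\Gamma_t]_e^2\,dt=\infty$.*

Mass must be able to split. Otherwise $K_2(t)=E\|Z_t\|_1^2$, which grows exponentially by (2.7), contrary to $L=1$. After a split, one of the two parts can move arbitrarily far from the other. So $c_e>0$ for an unbounded set of $e$.

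Let $H_x$ be the meeting time of two independent random walks started at $x$ and $0$, and let $h(x)=P(H_x<\infty)$. Two paths carry independent weights until they meet, so

$$\widehat\Gamma_\lambda(x)=E[e^{-\lambda H_x}]\,\widehat K_2(\lambda).$$

The function $h$ is proportional to the Green function of the difference walk. Hence $h(e+x)/h(e)\to1$ and $[h]_e/h(e)\to\sigma$ as $|e|\to\infty$. Choose $e$ with $c_e>0$ and $[h]_e>0$. For small $\lambda$, Lemma 2.2(b) gives

$$\int_0^\infty e^{-\lambda t}[\Gamma_t]_e\,dt\ge[\widehat\Gamma_\lambda]_e\ge c\lambda^{-1/2}.$$

If $[\Gamma_t]_e$ were square integrable, the left-hand side would be $o(\lambda^{-1/2})$ by Cauchy–Schwarz.

*Step 2. A renewal inequality.*

Let $\widetilde P$ be the Palm measure, that is, the joint law of the noise and a path $\xi$ from the origin obtained by weighting with the weight of $\xi$. Under $\widetilde P$, the noise off the path keeps its original law. The conditional expectation of $Z_t(\xi_t)$ given the noise and the path up to time $s$ is the martingale

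$$m_s=\sum_xZ_s(x)\,\Gamma_{t-s}(x-\xi_s),$$

and $\widetilde E[m_t^2]=K_3(t)$. The noise at the site $\xi_s+e$ alone produces quadratic variation at rate $Z_s(\xi_s+e)^2[\Gamma_{t-s}]_e^2$. Also,

$$\widetilde E[Z_s(\xi_s+e)^2]=\sum_yE[Z_s(y)Z_s(y+e)^2]\ge c_eK_3(s-1).$$

Consequently

$$K_3(t)\ge c_e\int_1^tK_3(s-1)\,[\Gamma_{t-s}]_e^2\,ds.$$

If $K_3\le1$, we may take Laplace transforms and divide by $\widehat K_3(\lambda)$. This gives $c_ee^{-\lambda}\int e^{-\lambda t}[\Gamma_t]_e^2\,dt\le1$ for all $\lambda>0$, contradicting Step 1. $\square$

## 3. The moment exponent

Let $M=\sup_{t\ge0,\,y}Z_t(y)$ be the height of the highest peak. In Sections 3.1–3.2 we assume that $p^*<\infty$.

### 3.1. Chains of peaks

The concatenation of peaks below is taken from Junk and Lacoin [15]. For $u>1$ and a finite set $F\subset[0,R]\times B_R$, let

$$A=\{Z^R_t(y)>u\text{ for some }(t,y)\in F\}.$$

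By right-continuity in $t$ and monotone convergence in $R$, we have $P(M>u)=\sup_{R,F}P(A)$.

On $A$, take the first successful point $(t,y)$, ordering by time first. Then ask for the translate of $A$ by $(t,y)$ to occur, and repeat. Let $A_n$ be the event that the first $n$ attempts succeed. Each attempt uses fresh noise, so:

- $P(A_n)=P(A)^n$;
- $A_n$ depends only on the noise in $[0,nR]\times B_{nR}$;
- on $A_n$, we have $Z_t(y)>u^n$ at some point of the $n$-fold sumset of $F$, which has at most $(n+1)^{|F|}$ points.

**Lemma 3.1.** (a) *$P(M>u)\le u^{-p^*}$ for all $u\ge1$, and the same holds for the dual.*

(b) *For each $\delta>0$ there are $u>1$, $R$ and $F$ with $P(A)\ge u^{-p^*-\delta}$.*

*Proof.* (a) Since $K_{p^*}\le1$, we have $P(A)^nu^{np^*}\le(n+1)^{|F|}$. Take $n$th roots and let $n\to\infty$. The argument applies equally to $Z^*$.

(b) Otherwise $P(M>u)\le u^{-p^*-\delta}$ for all $u>1$. Pick $p^*<p<p'<p^*+\delta$. Then $E[M^{p'}]<\infty$, and (2.2) gives $K_p(t)\le Ck_s(t)\le C(1+t)^d$. But $K_p$ grows exponentially. $\square$

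### 3.2. Counting the opportunities for a peak

Every space-time point can start a chain, but Lemma 3.1(a) limits the probability that any chain succeeds. Because the lattice has polynomial volume growth, this forces the following bound.

**Proposition 3.2.** *For each $\varepsilon>0$ there is a $\delta>0$ such that, for every $p\in(p^*-\delta,p^*)$,*

$$\int_0^TK_p(t)\,dt\le CT^\varepsilon,\qquad T\ge1.\tag{3.1}$$

*Proof.* Put $\kappa=4d+2$ and $\delta=\min\{\varepsilon/(3\kappa),1/2\}$. Take $u,R,F$ from Lemma 3.1(b). Fix $s\in[0,1)$ and a large $T$, and define

$$\mathcal V=\big((s+\mathbb Z)\cap[0,T]\big)\times B_{T^2},\qquad \mathcal N(h)=\sum_{(t,y)\in\mathcal V}P(Z_t(y)>h).$$

Note that $|\mathcal V|\le CT^{\kappa/2}$.

*Step 1. A bound on $\mathcal N$.*

Let $n$ be minimal with $u^n\ge T^\kappa$, and let $\pi=P(A_n)$. By Lemma 3.1,

$$u^{-n(p^*+\delta)}\le\pi\le T^{-\kappa}.$$

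In particular $\pi|\mathcal V|\le1/2$.

Split $\mathcal V$ into $(2nR+1)^{d+1}$ classes according to the residues of its coordinates modulo $2nR+1$. Within a class, the translates $A_n^\zeta$ of $A_n$ by the points $\zeta$ are independent. Order the class by time first. For $\zeta=(t,y)$ in the class, consider the event

$$\{Z_t(y)>h\}\cap A_n^\zeta\cap\bigcap_{\zeta'>\zeta}(A_n^{\zeta'})^c.$$

These events are disjoint, and each implies $M>hu^n$. The first condition involves only the noise before time $t$, and the others only the noise after time $t$. So the event has probability at least $\frac12\pi P(Z_t(y)>h)$.

Sum over $\zeta$ and over the classes. For $h\ge T^{-\kappa}$, Lemma 3.1(a) gives

$$\tfrac12\pi\,\mathcal N(h)\le(2nR+1)^{d+1}(hu^n)^{-p^*}.$$

Therefore

$$\mathcal N(h)\le C(\log T)^{d+1}T^{\kappa\delta}h^{-p^*},\qquad h\ge T^{-\kappa}.$$

*Step 2. Integration.*

Since $p\ge1/2$ and $0<p^*-p<\delta$,

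$$\sum_{(t,y)\in\mathcal V}E[Z_t(y)^p]\le|\mathcal V|\,T^{-\kappa p}+p\int_{T^{-\kappa}}^\infty h^{p-1}\mathcal N(h)\,dh\le C(\log T)^{d+1}T^{2\kappa\delta}.$$

For the remaining sites we have $E[Z_t(y)^p]\le CP_t(0,y)^{s'}$ for some $s'>0$. If $p\le1$, this is Jensen's inequality. If $p>1$, it follows from (2.2) with $p<p'<p^*$ and Lemma 3.1(a). Hence the sites with $|y|>T^2$ contribute $O(1)$ in total. All bounds are uniform in $s$, and integration over $s$ gives (3.1). $\square$

**Corollary 3.3.** *If $p^*>1$, then $p^*\ge1+2/d$. If $p^*=1$, then $K_\theta$ decays exponentially for some $\theta\in(0,1)$.*

*Proof.* If $p^*>1$, insert $K_p\ge k_p$ and (2.1) into (3.1). This gives $1-\frac d2(p^*-1)\le\varepsilon$ for every $\varepsilon>0$. If $p^*=1$, then (3.1) with $\varepsilon=1/2$ shows that $K_\theta(t)<1$ for some $\theta<1$ and some $t$. $\square$

### 3.3. A finite-time criterion

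For polymers, the stability of exponents above $1+2/d$ is due to Junk [14]. We obtain it from a Lyapunov function.

**Proposition 3.4.** *Let $1+2/d<p\le2$ and $\gamma=\min\{\frac d2(p-1)-1,\frac12\}$. There is a $c_1>0$, locally uniform in the data, with the following property. If*

$$\lambda^\gamma\big(1+\widehat K_p(\lambda)\big)<c_1\quad\text{for some }\lambda\in(0,1),\tag{3.2}$$

*then $\int_0^\infty K_p<\infty$.*

*Proof.* For summable $f\ge0$ put

$$V_\lambda(f)=\int_0^\infty e^{-\lambda t}\|fP_t\|_p^p\,dt,\qquad U_\lambda(f)=\int_0^\infty e^{-\lambda t}E\|fZ_{0,t}\|_p^p\,dt.$$

By (2.1), $V_0(f)<\infty$. By (2.5),

$$U_\lambda\le C\big(1+\widehat K_p(\lambda)\big)V_\lambda.\tag{3.3}$$

Let $\tau$ be an independent exponential time with rate $\lambda$. Integrate (2.4) over $u\ge0$ and average over $t=\tau$ to get

$$EV_0(fZ_{0,\tau})\le V_0(f)-V_\lambda(f)+CU_\lambda(f)\int_0^\infty(1-e^{-\lambda t})k_p(t)\,dt.$$

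The last integral is at most $C\lambda^\gamma$. If $c_1$ is small enough, (3.2) and (3.3) therefore give

$$EV_0(fZ_{0,\tau})\le V_0(f)-\tfrac12V_\lambda(f)\le V_0(f)-c\,U_\lambda(f).$$

Iterate this along the points $0=T_0<T_1<\cdots$ of a Poisson process with rate $\lambda$. The result is

$$\int_0^\infty K_p(t)\,dt=\sum_{n\ge0}EU_\lambda(Z_{T_n})\le V_0(\delta_0)/c.\qquad\square$$

By Proposition 3.2, $\widehat K_p(\lambda)\le C\lambda^{-\varepsilon}$ for $p$ just below $p^*$, with $\varepsilon$ as small as we like. Hence:

$$\text{if }1+2/d<p^*\le2,\text{ then (3.2) holds for all }p<p^*\text{ close enough to }p^*.\tag{3.4}$$

## 4. Survival versus extinction

### 4.1. Proof of Theorem 1.1

Along the way we also show that, in regimes (I) and (II),

$$\int_0^\infty\big(\|Z_t\|_2^2+\|Z^*_t\|_2^2\big)\,dt<\infty\quad\text{a.s.}\tag{4.1}$$

*Step 1. $L<1$.* The claims and (4.1) follow from Lemma 2.2(a) and (2.6).

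*Step 2. $L=1$.* By Lemmas 2.2–2.3, $2\le p^*<3$. Suppose that $p^*>2$, and take $p\in(2,p^*)$ satisfying (3.1). Log-convexity gives $K_2\le K_p^{1/(p-1)}$. By Hölder's inequality,

$$\int_0^TK_2\le CT^{1-(1-\varepsilon)/(p-1)}.$$

For small $\varepsilon$ the exponent is less than $1/2$, contradicting Lemma 2.2(b). Hence $p^*=2>1+2/d$.

By (3.4) and Proposition 3.4, $\int K_p<\infty$ for $p<2$ close to 2. Now (2.6) gives boundedness in $L^p$, and (4.1) follows from $\|Z_t\|_2^2\le\|Z_t\|_1^{2-p}\|Z_t\|_p^p$.

*Step 3. $L>1$ and $p^*>1$.* By Lemma 2.2(c) and Corollary 3.3, $1+2/d\le p^*<2$. In particular $d\ge3$.

We compare the total mass with the highest peak through a quadratic functional, following an idea of Carmona and Hu [23] that is also used in [15]. Choose $T$ with $K_2(T)\ge2$, and put

$$Q(f)=\int_0^TE\|fZ_{0,s}\|_2^2\,ds.$$

Since $\sum_x\Gamma_s(x)=E\|Z^*_s\|_1^2$, we have $Q(f)\le C\|f\|_2^2$. By the Markov property, the drift of $Q(Z_t)$ at a state $f\ge0$ is

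$$E\|fZ_{0,T}\|_2^2-\|f\|_2^2\ge(K_2(T)-1)\|f\|_2^2\ge\|f\|_2^2.$$

Thus, for every bounded stopping time $\tau$,

$$E\int_0^\tau\|Z_t\|_2^2\,dt\le CE\|Z_\tau\|_2^2\le CE\big[\|Z_\tau\|_\infty\|Z_\tau\|_1\big].\tag{4.2}$$

The martingale $\|Z_t\|_1$ has predictable quadratic variation at most $C\int\|Z_t\|_2^2\,dt$. Combining this with (4.2) and Young's inequality, we get

$$E\|Z_\tau\|_1^2\le2+CE\|Z_\tau\|_\infty^2.$$

Let $\tau$ be the minimum of $t$ and the first time at which some entry exceeds $u\geq1$. The jumps are bounded, so $\|Z_\tau\|_\infty\le C(M\wedge u)$. Apply Doob's inequality, let $t\to\infty$, and use Lemma 3.1(a) with $p^*<2$:

$$P\Big(\sup_t\|Z_t\|_1>u\Big)\le P(M>u)+Cu^{-2}E[(M\wedge u)^2]\le Cu^{-p^*}.$$

This gives boundedness in $L^p$ for $p<p^*$. Also, (4.2) shows that $\int_0^\infty\|Z_t\|_2^2\,dt<\infty$ on $\{M\le u\}$ for every $u$. The same argument applies to $Z^*$, which proves (4.1).

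In Steps 2 and 3, unboundedness in $L^2$ is part of Lemma 2.2. Unboundedness in $L^p$ for $p>p^*$ follows from $E\|Z_t\|_1^p\ge K_p(t)$.

*Step 4. $p^*=1$.* Use Corollary 3.3 and $\|Z_t\|_1^\theta\le\sum_yZ_t(y)^\theta$.

Finally, $\sum_yE[Z_t(y)\log Z_t(y)]$ is the derivative at $p=1$ of the convex function $p\mapsto K_p(t)$, and $K_1(t)=1$. If this derivative is positive, then $p^*=1$. Conversely, if $p^*=1$, then $K_\theta(t)<1$ for some $\theta<1$ and some $t$, so the derivative is positive. $\square$

### 4.2. Proof of Theorem 1.2 and Corollary 1.3

The conditions $K_\theta(t)<1$ and $K_p(t)>1$ are open in the data. Hence regime (III) is open and $p^*$ is upper semicontinuous. Regime (I) is open by (1.4).

Consider data in regime (II) with $p^*>1+2/d$, and choose $p$ and $\lambda$ as in (3.4). By Jensen's inequality, $t\mapsto E\|Z_t\|_1^p$ is submultiplicative. For the given data it is bounded, so $E\|Z_T\|_1^p<e^{\lambda T/2}$ for some $T$. This inequality persists for nearby data, for which therefore $K_p(t)\le Ce^{\lambda t/2}$.

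By dominated convergence, (3.2) also persists. Proposition 3.4 then gives $p^*\ge p$ for all nearby data. So $p^*\wedge2$ is lower semicontinuous at every point with $p^*>1+2/d$, and no such point lies on the boundary of (III). At points with $p^*=1+2/d$, lower semicontinuity within the complement of (III) follows from Corollary 3.3. This proves Theorem 1.2.

For Corollary 1.3(a), extinction is monotone in $b$ ([11], Section 4.1.2) and occurs for large $b$ [21]. So regime (III) is $(b_*,\infty)$, and $p^*(b_*)=1+2/d<2=p^*(b_2)$.

For part (b), the set $\{\lambda>0:p^*>1\}$ is closed and contains a neighborhood of $\lambda_2$. On this set the contact process survives. The contact process dies out for $\lambda\le\lambda_c$ [3], so the set is contained in $(\lambda_c,\infty)$. $\square$

### 4.3. Proof of Theorem 1.4

Let $Y$ be the kernel of the system under consideration, so $Y=Z$ or $Y=Z^*$, and let $Y^*$ be the other kernel. For finitely supported $f\ge0$ put $f_t=fY^*_{0,t}$, independently of $X(0)$. Then

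$$\langle X(t),f\rangle\overset d=\langle X(0),f_t\rangle.\tag{4.3}$$

*Part* (a). By Theorem 1.1, the limits $\Theta\lim_{t\to\infty}\sum_xY_{-t,0}(x,y)$ exist in $L^1$. Let $\nu_\Theta$ be their joint law. It is invariant and has mean $\Theta$. It is shift-ergodic because it is a factor of the i.i.d. noise. Its Laplace functional at $f$ is $Ee^{-\Theta m_\infty}$, where $m_\infty=\lim_t\|f_t\|_1$.

For $k\in[-\pi,\pi]^d\setminus\{0\}$, the Fourier transform $\Phi_t(k)=\sum_yf_t(y)e^{ik\cdot y}$ satisfies

$$d\Phi_t(k)=-\phi(k)\Phi_t(k)\,dt+dm_t(k),\qquad \operatorname{Re}\phi(k)>0.$$

The martingale $m(k)$ has predictable quadratic variation at most $C\int\|f_t\|_2^2\,dt$. It converges by (4.1), so $\Phi_t(k)\to0$ a.s.

Let $X(0)$ be bounded and shift-ergodic with mean $\Theta$. Its covariance has a spectral measure $\mu$ with no atom at $0$. Given $f_t$, the mean square of $\langle X(0),f_t\rangle-\Theta\|f_t\|_1$ equals $\int|\Phi_t|^2\,d\mu$. This tends to zero a.s. by dominated convergence. Hence

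$$\langle X(0),f_t\rangle\to\Theta m_\infty\quad\text{in probability.}$$

Truncation extends this to all shift-ergodic laws with finite mean, because $E\langle(X(0)-n)_+,f_t\rangle=\|f\|_1E(X_0(0)-n)_+$. By (4.3), this proves convergence to $\nu_\Theta$.

If the mean is infinite, truncation shows that $\langle X(0),f_t\rangle\to\infty$ in probability on $\{m_\infty>0\}$. So almost every ergodic component of a shift-invariant equilibrium has finite mean, and the equilibrium is a mixture of the $\nu_\Theta$.

*Part* (b). Let $X(0)$ be distributed according to a shift-invariant equilibrium $\nu$. Note that (S) holds for $Z$ if and only if it holds for $Z^*$.

*Step 1. Equilibria grow subexponentially in space.*

Fix $\varepsilon\in(0,1)$. Let $\mathcal E$ be the event that $X_x(0)>e^{\varepsilon|x|}$ for infinitely many $x$. Given a large $R_0$, choose on $\mathcal E$, as a function of $X(0)$, such a site $x$ with $R:=|x|\ge R_0$.

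Put $\delta=\varepsilon/(4C_0)$. For integers $n\in[\delta R,2\delta R]$ and sites $|y|\le C_0n$, we have $x+y\in B_{2R}$ and

$$Y_{0,n}(x,x+y)\ge e^{-C_0n}\quad\Longrightarrow\quad X_{x+y}(n)\ge e^{\varepsilon R/2}\ge e^{\varepsilon R_0/2}.$$

Let $\rho_R$ be the fraction of the integer points $(n,z)\in[0,2R]\times B_{2R}$ at which $X_z(n)\ge e^{\varepsilon R_0/2}$. By (S), $E[\rho_R\mid X(0)]\ge2c$ on $\mathcal E$, where $c>0$ does not depend on $R_0$. Since $\rho_R\le1$, it follows that $P(\rho_R\ge c\mid X(0))\ge c$ on $\mathcal E$.

The field $(X_z(n))$ is stationary in space and time. Wiener's maximal ergodic inequality therefore gives

$$c\,P(\mathcal E)\le P\Big(\sup_{R'}\rho_{R'}\ge c\Big)\le\frac Cc\,\nu\big(X_0\ge e^{\varepsilon R_0/2}\big).$$

Letting $R_0\to\infty$, we get $P(\mathcal E)=0$.

*Step 2. Subexponential configurations die out.*

By Step 1, $X_x(0)\le D\,e^{\varepsilon|x|}$ for all $x$, with a finite random $D$. The function

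$$K^\varepsilon_\theta(t)=\sum_xe^{\theta\varepsilon|x|}E[Z_t(x)^\theta]$$

is submultiplicative. By Theorem 1.1 and dominated convergence, $K_\theta^\varepsilon(t_0)<1$ for suitable $\theta$, $t_0$ and $\varepsilon$. Now

$$X_0(nt_0)\le D\sum_xe^{\varepsilon|x|}Y_{0,nt_0}(x,0),$$

and the sum has $\theta$th moment at most $K_\theta^\varepsilon(t_0)^n$. So $X_0(nt_0)\to0$ in probability, and $\nu=\delta_{\underline0}$.

*Step 3. The examples.*

For the parabolic Anderson model, let $y$ be a sum of at most $t$ steps from the support of $a$. There are at least $ct^d$ such sites. By Jensen's inequality,

$$E\log Z_t(y)\ge\log P_t(0,y)-bt/2\ge-Ct,$$

while $E\log^+Z_t(y)\le1$. Markov's inequality gives (S).

For potlatch, fix $x_0\ne0$ with $\mathsf p(x_0)>0$. Consider a path that makes one step at each mark it meets. It follows a fixed route of at most $t/2$ steps to $y$, and then alternates between $y$ and $y+x_0$. The number of marks it meets is Poisson with mean $t$, and $E\log U>-\infty$. So with probability at least $1/2$ it ends in $\{y,y+x_0\}$ with weight at least $e^{-Ct}$. This gives (S).

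For the binary contact path process, all nonzero entries of $Z_t$ are at least $e^{-Ct}$. If $\lambda>\lambda_c$, then (S) follows from the shape theorem for the supercritical contact process [3]. If $\lambda\le\lambda_c$, then $f_t=0$ eventually, and (4.3) shows directly that $\nu=\delta_{\underline0}$. $\square$

### 4.4. Proof of Theorem 1.5

*Part* (a). Let $1<p<p^*(b)\wedge2$. By Theorem 1.2 there is a $b'\in(b,b_*)$ with $p<p^*(b')$. Choose $C_1$ with $g(x)\le b'x^2+C_1$.

Let $f_t$ be the dual parabolic Anderson process with parameter $b'$, started from $\delta_0$. With further independent Brownian motions $W'_y$, put

$$G_t=\sqrt{C_1}\sum_y\int_0^tf_s(y)\,dW'_y(s).$$

Take $(f,G)$ independent of $X$, and let $\varphi(x)=(1+x^2)^{p/2}$. This function is convex and has a bounded second derivative. Apply Itô's formula to $X$ and to $(f,G)$ separately. The migration terms cancel, and with $S_s=\langle X(s),f_{t-s}\rangle+G_{t-s}$ we find

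$$\frac d{ds}E\varphi(S_s)=\frac12E\Big[\varphi''(S_s)\sum_yf_{t-s}(y)^2\big\{g(X_y(s))-b'X_y(s)^2-C_1\big\}\Big]\le0.$$

Hence

$$E\varphi(X_0(t))\le E\varphi(\Theta\|f_t\|_1+G_t)\le C+CE\|f_t\|_1^p+CE\Big(\int_0^t\|f_s\|_2^2\,ds\Big)^{p/2}.$$

The martingale $\|f_t\|_1$ has quadratic variation $b'\int\|f_s\|_2^2\,ds$. So the right-hand side is bounded in $t$, by Theorem 1.1 and the Burkholder–Davis–Gundy inequality.

The solution depends continuously on its initial state in a weighted $\ell^1$ space [22]. Therefore any limit point of the time-averaged laws is a shift-invariant equilibrium. By uniform integrability its mean is $\Theta$.

*Part* (b). *Step 1. Reduction.*

We use the comparison theorem of Cox, Fleischmann and Greven [9]: increasing $g$ increases $Ee^{-\lambda X_0(t)}$ for all $\lambda,t>0$ (see also (4.20) in [11]). Fix $b'\in(b_*,b)$. We may thus replace $g(x)$ by a smaller function $\beta(x)^2x^2$, where $\beta$ is Lipschitz, $0<\beta\le\sqrt{b'}$ on $(0,\infty)$, and $\beta=\sqrt{b'}$ on some interval $[x_1,\infty)$.

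Then $X(t)=X(s)\mathcal Z_{s,t}$, where $\mathcal Z\ge0$ is the kernel of the linear equation with the adapted noise coefficient $\beta(X_y)$. Given the past at time $s$, its mean is $P_{t-s}$. Let $Z$ be the kernel with constant coefficient $\sqrt{b'}$ and the same noise. By Theorem 1.1 there are $\theta\in(0,1)$ and $T$ with $K_\theta(T)<1/4$.

*Step 2. A high peak evolves almost linearly.*

Condition on $X(s)$, and put $u=X_0(s)>0$ and $D_t=\mathcal Z_{s,t}(0,\cdot)-Z_{s,t}(0,\cdot)$. Since $X_y(t)\ge u\mathcal Z_{s,t}(0,y)$, the two coefficients differ only where $\mathcal Z_{s,t}(0,y)<x_1/u$. Itô's formula gives

$$\frac d{dt}E\|D_t\|_2^2\le2b'E\|D_t\|_2^2+2b'x_1/u.$$

So $E\|D_{s+T}\|_2^2\le C/u$, whatever the rest of the configuration. For every $R$,

$$\sum_yE[\mathcal Z_{s,s+T}(0,y)^\theta]\le K_\theta(T)+|B_R|(C/u)^{\theta/2}+\sum_{|y|>R}P_T(0,y)^\theta.$$

Choosing first $R$ and then $u_0$ large, we make this at most $1/2$ whenever $u>u_0$.

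*Step 3. Extinction.*

The function $\psi(x)=\min\{x,u_0^{1-\theta}x^\theta\}$ is subadditive. By shift invariance,

$$E\psi(X_0(s+T))\le\sum_xE\psi\big(X_x(s)\mathcal Z_{s,s+T}(x,0)\big)=\sum_yE\psi\big(X_0(s)\mathcal Z_{s,s+T}(0,y)\big).$$

Given $X(s)$ with $X_0(s)=u$, the last sum is at most $u=\psi(u)$ if $u\le u_0$. By Step 2, it is at most $\psi(u)/2$ if $u>u_0$. Hence

$$E\psi(X_0(s+T))\le E\psi(X_0(s))-\tfrac12u_0\,P(X_0(s)>u_0).$$

Since $0\le E\psi(X_0(s))\le\Theta$, it follows that

$$\int_0^\infty P(X_0(s)>u_0)\,ds<\infty.$$

By one-dimensional comparison, $X_0$ dominates the solution of $d\eta=-\|a\|_1\eta\,dt+\beta(\eta)\eta\,dW_0$. This diffusion is nondegenerate on $(0,\infty)$. Started from any $\delta>0$, it spends a positive expected time above $u_0$ during a unit interval. Therefore

$$P(X_0(t)\ge\delta)\le C_\delta\int_t^{t+1}P(X_0(s)>u_0)\,ds\to0.\qquad\square$$
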